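# Spectral realization for ergodic actions of $PSL_2(\mathbb R)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $U$ be a separable unitary representation of $PSL_2(\mathbb R)$ whose support is the whole unitary dual. Suppose that $U$ contains the trivial representation once and every discrete series representation infinitely many times. It is shown that $U$ is the Koopman representation of uncountably many pairwise disjoint free mixing actions. Thus every measure of full support on the non-trivial spherical dual is realized, with every multiplicity function. The proof rests on a surgery of closed hyperbolic surfaces which gives exact control of finitely many Laplace eigenvalues.

## 0. Introduction

Let a locally compact second countable group $G$ act on a standard probability space $(X,\mu)$ by measure preserving transformations $T=(T_g)_{g\in G}$. The Koopman representation of $T$ is given by
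$$U_T(g)f:=f\circ T_g^{-1},\qquad f\in L^2(X,\mu).$$
Suppose that $T$ is ergodic and $U_T$ is a direct sum of irreducible representations. For Abelian $G$, von Neumann's theory [Ne] supplies the following facts.

- (A1) *Rigidity:* $U_T$ determines $T$ up to isomorphism.
- (A2) *Realization:* the representations which occur are exactly the multiplicity free sums over countable subgroups of $\widehat G$.

Mackey [Ma] studied non-Abelian groups under the assumption that the irreducible components are finite dimensional. Danilenko and Lemańczyk [DL] passed to infinite dimensional components. They considered *odometers*, i.e. inverse limits of homogeneous spaces $G/\Gamma_j$, for the Heisenberg group. They found all spectra of these odometers and disproved (A1). The spectrum in their setting still obeys strong algebraic restrictions, as in (A2).

Behind these results stands the general *spectral realization problem*: which unitary representations of $G$ are Koopman representations of ergodic actions? For $G=\mathbb Z$ it includes the problems of Banach and Rokhlin (see [Da], and [Ke, Appendix H] for other groups).

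We study this problem for $G=PSL_2(\mathbb R)$. The non-trivial irreducible representations of this group are the spherical ones $\pi_\lambda$, indexed by the Laplace eigenvalue $\lambda>0$, and the discrete series $\mathcal D_k^\pm$, $k=2,4,\dots$. Given a probability measure $\sigma$ on $(0,\infty)$ and a Borel map $m:(0,\infty)\to\mathbb N\cup\{\infty\}$, put
$$U_{\sigma,m}:=1\oplus\int^\oplus\bigoplus_1^{m(\lambda)}\pi_\lambda\,d\sigma(\lambda)\oplus\bigoplus_k\bigoplus_1^\infty(\mathcal D_k^+\oplus\mathcal D_k^-).$$

**Main Theorem.** *Suppose that $\sigma$ gives positive mass to every open interval. Then for every $m$ and every ergodic $G$-action $R$ there is a free mixing $G$-action $T$, disjoint from $R$, such that $U_T$ is unitarily equivalent to $U_{\sigma,m}$.*

For instance, the spherical spectrum can be simple Lebesgue, or singular continuous with any multiplicities. It can also be any countable dense set with any multiplicities. Each choice is realized by uncountably many pairwise disjoint actions (Corollary 6.5). So in this class (A1) fails for *every* spectrum, and no restriction like (A2) remains.

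We also characterize the principal series parts of the Koopman representations of free ergodic actions (Corollary 6.6). Finally, we show that the universal $G$-odometer is not spectrally determined (Corollary 6.7). The theorem does not cover representations with a spectral gap; see Section 7.

Earlier work on realization for $PSL_2(\mathbb R)$ concerns transitive actions, whose spectra are strongly constrained [KMP]. Adve [Ad] characterized the representations $L^2(G/\Gamma)$, $\Gamma$ cocompact, among those with locally finite spectrum by the existence of an equivariant multiplication. On the geometric side, Colin de Verdière [CdV] prescribed finite parts of the Laplace spectrum using arbitrary metrics. An approximate version in constant curvature, with the curvature rescaled, is given in [Mu].

We need curvature $-1$, exact eigenvalues of any size, and control of the eigenfunctions. These are provided by Theorem 5.1. Its idea is to cut long cyclic covers of the given surfaces and to join them through a compact piece which is transparent at the given eigenvalues.

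Several ingredients have antecedents. The passage from approximate to exact spectral data by topological stability is due to Colin de Verdière [CdV]. Obstacles invisible at prescribed frequencies appear in waveguide theory [BN]. Removing cusp forms by deformation is an idea of Phillips and Sarnak [PS], and Judge [Ju] used cone angles for this purpose. Other sources are indicated where they are used.

The paper is organized as follows. Section 1 contains preliminaries. In Section 2 we develop a calculus for gluing surfaces at fixed eigenvalues. In Section 3 we show how to detect all solutions by their constant terms in cusps. Arbitrary scattering data are realized in Section 4. The surgery theorem is proved in Section 5 and the Main Theorem in Section 6. Section 7 contains open problems.

## 1. Preliminaries on $PSL_2(\mathbb R)$

From now on $G=PSL_2(\mathbb R)$ and $K=PSO(2)$. For a unitary representation $U$, let $\Delta\ge0$ be the Casimir operator on the $K$-fixed vectors. For such vectors,
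$$\langle U(g)v,v'\rangle=\langle\varphi_\Delta(g)v,v'\rangle,\tag{1-1}$$
where $\varphi_\lambda$ is the spherical function of $\pi_\lambda$. The representation $U$ is determined by $\Delta$ and the multiplicities of the $\mathcal D_k^\pm$. Ergodic $G$-actions are mixing [HM].

By a *surface* we mean an oriented hyperbolic 2-orbifold, possibly disconnected. If $\Gamma$ is a cocompact lattice, the operator $\Delta$ of $L^2(G/\Gamma)$ is the Laplacian of $K\backslash G/\Gamma$. We view 1-forms as functions on the unit tangent bundle $G/\Gamma$. Every real harmonic 1-form of norm one generates $\mathcal D_2^+\oplus\mathcal D_2^-$, and its diagonal matrix coefficient is always the same.

**Lemma 1.1.** *If $T$ is free, then the spectrum of $\Delta$ contains $[1/4,\infty)$ and each $\mathcal D_k^\pm$, $k\ge4$, has infinite multiplicity in $U_T$.*

*Proof.* By the cross-section theorem [Fo], for each compact $Z\subset G$ there is a set $Y\subset X$ with a non-zero non-atomic measure such that the action map $Z\times Y\to X$ is injective and measure preserving. Take $\xi\in C_c(G)$ and orthonormal $h_1,\dots,h_n\in L^2(Y)$. If $Z$ is large, the vectors $\xi\otimes h_i$ have, on a prescribed compact set, the matrix coefficients of $n$ orthogonal copies of $\xi$ in the regular representation. This gives the first claim. For $k\ge4$, the projection onto the extreme weight vectors of type $\mathcal D_k^\pm$ is $U_T(d)$ for some $d\in L^1(G)$. Hence its rank is at least $n$. ∎

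**Lemma 1.2.** *For each ergodic action $R$ there is $\ell_*>0$ such that $G/\Gamma$ is disjoint from $R$ whenever the closed surface $K\backslash G/\Gamma$ has a closed geodesic of length $\ell_*$.*

*Proof.* By Ratner's theorem [Ra], $G/\Gamma$ and $G/\Gamma'$ are disjoint unless $\Gamma$ is commensurable with a conjugate of $\Gamma'$. Joinings of two disjoint systems with $R$ map their mean zero functions to orthogonal subspaces of $L^2(R)$. By separability, only countably many commensurability classes are not disjoint from $R$. They involve only countably many lengths. ∎

We now introduce a topology in which actions will be approximated. Let $\mathcal F$ be the real space $L^2(G,w\,dg)$, where $w(g)=c\|g\|^{-4}$ has integral one. The group acts on $\mathcal F$ by left translations. For a finite dimensional Euclidean space $E$, put $\mathcal F^E:=\operatorname{Hom}(E,\mathcal F)$. Let $\mathcal M(E)$ be the set of invariant probability measures on $\mathcal F^E$ with finite second moment. It is complete in the quadratic Wasserstein metric.

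A linear map $W:E\to L^2(X,\mu)$ with real values defines an equivariant map $x\mapsto F_x\in\mathcal F^E$ by $F_x(v)(g):=(U_T(g)Wv)(x)$. The image of $\mu$ is the *law* of $W$. Conversely, each $\nu\in\mathcal M(E)$ is the law of a map $W_\nu:E\to L^2(\nu)$. Indeed, by Fubini's theorem $U(g)^{-1}[F\mapsto F(v)(g)]$ does not depend on $g$ almost everywhere.

For bounded continuous $\Phi$ on $\mathcal F^E$ we have
$$\begin{aligned}\langle U(h)W_\nu v,W_\nu v'\rangle&=\iint F(v)(gh)F(v')(g)\,w(g)\,dg\,d\nu(F),\\ \langle\Phi,W_\nu v\rangle&=\iint\Phi(g^{-1}F)F(v)(g)\,w(g)\,dg\,d\nu(F).\end{aligned}\tag{1-2}$$
Hence these quantities are continuous and affine in $\nu$.

We call a subset of $\mathcal M(E)$ *convex* if it contains the barycenter of every probability measure on each of its compact subsets. Balls are convex.

## 2. Surfaces with ends

In this section we attach to a surface a Lagrangian subspace, which plays the role of its scattering matrix, and study its behaviour under gluing.

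In Sections 2–4 a finite set $\Lambda\subset(0,\infty)$ of *energies* is fixed. A *solution* is a real function with $\Delta u=\lambda u$, where $\lambda\in\Lambda$ is usually omitted from the notation. An energy is *high* if $\lambda=1/4+k^2$ with $k>0$. It is *low* if $\lambda=s(1-s)$ with $1/2\le s<1$. A quantity depending on a small parameter $\ell$ is *tame* if it is $O(\ell^{-C})$ for some $C$.

**(A) Cusps and necks.** A cusp has the metric $y^{-2}(dx^2+dy^2)$, where $x\in\mathbb R/\mathbb Z$ and $y\ge a$. The *neck* around a geodesic of small length $\ell$ has the metric
$$\ell^2\sin^{-2}(\ell y)(dx^2+dy^2),\qquad a\le y\le\pi/\ell-a.$$
Fix $a\ge10$ so large that $\lambda$ times the conformal factor is at most 1 in both cases.

The Fourier modes of a solution satisfy $u_n''=(4\pi^2n^2-q(y))u_n$ with $0\le q\le1$. By the maximum principle, the sum $u^{>j}$ of the modes with $|n|>j\ge0$ satisfies
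$$\|u^{>j}(y)\|\le e^{-(2\pi j+6)(y-a)}\|u(a)\|+e^{-(2\pi j+6)(\pi/\ell-a-y)}\|u(\pi/\ell-a)\|.\tag{2-1}$$
For a solution of polynomial growth in a cusp the last term is absent.

The *trace* of $u$ at a cusp, or at an end of a neck, is $(u_0(a),u_0'(a))\in V:=\mathbb R^2$. We endow $V$ with the Wronskian form and identify it with the space of solutions of $-y^2e''=\lambda e$. Put
$$D_de(y):=e(dy),\qquad A:=y\partial_y-\tfrac12.$$
For low $\lambda$, let $o\subset V$ be the line spanned by $y^{1-s}$. The two traces of a solution in a neck are related by an involution $\Theta_\ell$ of $V$ with determinant $-1$.

**Lemma 2.1.**

(i) *$\|\Theta_\ell\|$ is tame.*

(ii) *At low energies the graph of $\Theta_\ell$ tends to $o\oplus o$ as $\ell\to0$. In particular, $\Theta_\ell l\to o$ uniformly for lines $l$ bounded away from $o$.*

(iii) *There are $\ell_n\to0$ such that, at all high energies and locally uniformly in $t$,*
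$$\Theta_{e^t\ell_n}\to\Theta(t):=e^{tA}\Theta(0)e^{-tA}.$$
*The matrix $\Theta(0)$ does not normalize $\mathbb RA$. For each line $l$, the point $\Theta(t)l$ runs around $\mathbb P(V)$ with non-zero speed.*

*Proof.* The zero mode is $f(\ell y)$, where $-\sin^2\eta\,f''(\eta)=\lambda f(\eta)$. The leading asymptotics of $f$ at $0$ and at $\pi$ are elements of $V$. Let $\Theta(0)$ be the matrix connecting them. Then
$$\Theta_\ell=(I+O(\ell^2))\,D_\ell\Theta(0)D_\ell^{-1}\,(I+O(\ell^2)).$$
This gives (i). It gives the convergence in (iii) if $\ell_n^{ik}\to1$ for all the relevant $k$.

Let $r$ be the signed distance to the geodesic. Then $v=\sqrt{\cosh r}\,f$ satisfies
$$-v''+\frac{v}{4\cosh^2r}=(\lambda-\tfrac14)v.$$
At a low energy this equation has no non-zero bounded solution, so $\Theta(0)$ does not preserve $\mathbb Ry^s$. Therefore $D_\ell\Theta(0)D_\ell^{-1}$ is asymptotic to a large multiple of a matrix with kernel and range $o$. This proves (ii).

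At a high energy the reflection probability of this potential is $\cosh^{-2}\pi k\ne0$ [LL, §25]. So $\Theta(0)$ does not permute the eigenlines of $A$. Finally,
$$\Theta(t)^{-1}\dot\Theta(t)=e^{tA}\,\Theta(0)^{-1}A\Theta(0)\,e^{-tA}-A.\tag{2-2}$$
This is a sum of two elliptic matrices with the same sense of rotation, because $\det\Theta(0)=-1$. Hence it is elliptic. ∎

**(B) Periodic ends.** The proof of the next lemma uses harmonic Morse phases, as in [Bk] and [GT].

**Lemma 2.2.** *Let $S$ be a connected closed surface without cone points. There are a non-separating simple closed geodesic $\gamma$ and $z\in\mathbb C^*$ such that no $\lambda\in\Lambda$ is an eigenvalue of the Laplacian twisted by the character $z^{\langle\cdot,\gamma\rangle}$.*

*Proof.* The complex characters of $\pi_1(S)$ for which $\lambda$ is an eigenvalue form an analytic set. It suffices to show that this set is proper. Indeed, it is then nowhere dense in the unitary characters, so a torsion character avoids it for all $\lambda\in\Lambda$. Every torsion character has the required form, since primitive homology classes contain simple closed geodesics.

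Choose a real harmonic form $\alpha$ with integer periods and simple zeros. Put $F:=\exp(2\pi i\int\alpha)$. Fix a non-trivial unitary flat line bundle and add the holomorphic form $t\,\partial\log F$, $t\in\mathbb N$, to its connection. The twisted equation becomes
$$\partial(F^t\bar\partial u)=F^tu\,\rho,$$
where $\rho$ is a fixed 2-form.

Cut out discs of radius $t^{-1/2}$ about the zeros of $\alpha$, integrate by parts outside them, and use $H^1\subset L^p$ for large $p$. This yields
$$\Big|\int F^{\pm t}b\bar c\Big|\le Ct^{-2/3}\|b\|_{H^1}\|c\|_{H^1}.$$
Write $F^t\bar\partial u=h+v$ with $h\in\ker\partial$ and $v\perp\ker\partial$. By ellipticity, $\|v\|_{H^1}\le C\|u\|$. Since $\bar\partial$ is injective, $\|u\|\le C\|F^{-t}(h+v)\|_{H^{-1}}$. Hence $\|u\|\le Ct^{-2/3}\|h\|$ for large $t$. As $h\perp\bar\partial u$, we obtain
$$\Big|\int F^{-t}|h|^2\Big|=|\langle F^{-t}v,h\rangle|\le Ct^{-4/3}\|h\|^2.$$

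The zeros $p$ of $\alpha$ are saddles. By stationary phase the integral on the left equals
$$t^{-1}\sum_pc_pF(p)^{-t}|h(p)|^2+O(t^{-2})\|h\|^2,\qquad c_p>0.$$
If $h$ vanishes at every $p$, then $h/\alpha^{0,1}$ is an antiholomorphic section of our unitary bundle, so $h=0$. Thus $\sum c_p|h(p)|^2$ is positive definite on the finite dimensional space $\ker\partial$. Choose a large $t$ with all $F(p)^t$ close to 1. Then $h=0$, and hence $u=0$. ∎

Let $\widetilde S$ be the infinite cyclic cover defined by $\gamma$. It is a chain of copies $P_n$, $n\in\mathbb Z$, of $S$ cut along $\gamma$. If $S$ is disconnected, we do this in each component. Denote by $\|u\|_n$ the norm in $L^2(P_n)$, and by $\omega(u,v)$ the flux $\int(u\,\partial_\nu v-v\,\partial_\nu u)$ through a lift of $\gamma$.

By Lemma 2.2 the twisted resolvent is meromorphic in $z$, with polar parts of finite rank. We use the standard consequences [Ku]. For small $\kappa>0$, the operator $\Delta-\lambda$ has bounded inverses $\mathcal G_\pm$ for the norms $(\sum e^{\pm2\kappa n}\|u\|_n^2)^{1/2}$. The difference $\mathcal G_+-\mathcal G_-$ maps the compactly supported functions onto a finite dimensional space $\mathcal P$ of solutions of polynomial growth.

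Green's formula gives $\omega((\mathcal G_+-\mathcal G_-)f,p)=\pm\int fp$ for $p\in\mathcal P$. Hence $\omega$ is non-degenerate on $\mathcal P$. The *trace* of a solution $u$ on $P_1\cup\dots\cup P_N$ is the unique $p\in\mathcal P$ with $\omega(u-p,\mathcal P)=0$. We have
$$\|u-p\|_n\le C\big(e^{-\kappa n}\|u\|_1+e^{-\kappa(N-n)}\|u\|_N\big),\qquad1<n<N.\tag{2-3}$$
To see this, cut $u$ off inside $P_1$ and $P_N$ and write $(\Delta-\lambda)\chi u=f_1+f_N$. Then
$$\chi u=\mathcal G_+f_1+\mathcal G_-f_N+(\mathcal G_+-\mathcal G_-)f_N,$$
and the first two terms have zero trace. By (2-3), $\mathcal P$ contains the lifts of the eigenfunctions of $S$ with eigenvalue $\lambda$.

**(C) Gluing.** A *surface with ends* $Y$ consists of a compact core, finitely many cusps and, possibly, the two halves of $\widetilde S$. We include in the core the part $y\le a+1$ of each cusp and two cells of each periodic end. Solutions on $Y$ are assumed to grow at most polynomially in $y$ and in $n$, unless stated otherwise.

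The traces of a solution form a vector in the symplectic space $\mathcal X$, which is the sum of one copy of $V$ for each cusp and, if there are periodic ends, of $\mathcal P\oplus\mathcal P$. The set $L(Y)$ of these vectors is isotropic by Green's formula.

We call $Y$ *regular* if solutions are determined by their traces. A surface without periodic ends is *non-resonant* at a low energy if no non-zero solution has all its traces in $o$. A *family* of surfaces is continuous in Fenchel–Nielsen coordinates and has a compact parameter set.

We use three operations. None of them changes $\mathcal X$.

1. *Opening a cusp.* Replace it by a boundary geodesic of length $\ell$, keeping the other Fenchel–Nielsen coordinates. Solutions are required to be constant on this geodesic. The result is denoted by $Y^\ell$.
2. *Joining two cusps.* Open both and glue them into a neck. We consider *broken* solutions, whose zero mode and its derivative may jump at the middle of the neck.
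3. *Joining the periodic ends.* Replace them by $P_1\cup\dots\cup P_N$. The Cauchy data of a broken solution may jump by an element of $\mathcal P$ across a middle lift of $\gamma$.

As $\ell\to0$, the metrics on the cores converge smoothly to the original one.

**Lemma 2.3.** *Apply some of these operations to a regular family $Y_\tau$. If the lengths $\ell$ are small and $N$ is large, the resulting solutions satisfy $\|u\|_{L^2(\mathrm{core})}\le C|\operatorname{tr}u|$. Their traces form a Lagrangian subspace, which is continuous in the parameters and tends to $L(Y_\tau)$ uniformly in $\tau$. The Lagrangians given by operations 1 and 2 differ by $O(e^{-1/\ell})$.*

*Proof.* Normalize solutions on the core. Their traces are then bounded. By (2-1) and (2-3) the solutions are bounded on every larger compact set. In operation 3 we first subtract from each half its trace, and then apply (2-3). By elliptic regularity, each sequence of normalized solutions has a subsequence converging to a normalized solution on some $Y_\tau$, and the traces converge too. We refer to this as *compactness*. It does not use regularity. For a regular family it gives the estimate.

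If no ends remain, prescribe the boundary constants and the jumps. These are $\frac12\dim\mathcal X$ parameters in a problem of index zero. So the solution space has dimension at least $\frac12\dim\mathcal X$. By compactness this bound passes to surfaces with ends. Together with isotropy, it shows that all the trace spaces are Lagrangian. Continuity and convergence now follow from compactness.

Finally, apply Green's formula to a solution from operation 1 and one from operation 2. The symplectic product of their traces is a boundary term involving only the non-zero modes at the middles of the necks. It is $O(e^{-1/\ell})$ by (2-1). Two almost skew-orthogonal Lagrangians are correspondingly close. ∎

Let $\mathcal X=\mathcal X'\oplus\mathcal X''$, and let $L\subset\mathcal X$ and $B\subset\mathcal X''$ be Lagrangian. We call them *transversal* if $L\cap(0\oplus B)=0$. In this case the *reduction*
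$$L_B:=\{x'\mid(x',x'')\in L\text{ for some }x''\in B\}$$
is Lagrangian and depends smoothly on $(L,B)$. Its derivatives are bounded by negative powers of the angle between $L$ and $0\oplus B$.

Join some pairs of cusps of a regular surface by necks with lengths comparable to $\ell$. At some other cusps we may *impose a line*, i.e. require the trace to lie in it. The true solutions are then the broken solutions whose traces at these cusps lie in a Lagrangian $B$. Here $B$ is a sum of graphs of the $\Theta_\ell$ and of the imposed lines. We call $(L(Y^\ell),B)$ the *ideal network*. It is *tame* if its angle is at least $\ell^C$. Lemma 2.3 yields the following.

**Corollary 2.4.** *If the ideal network is tame, then the true solutions are determined by their remaining traces. These traces form a Lagrangian at distance $O(\ell^\infty)$ from $L(Y^\ell)_B$.*

The network is tame if its limit as $\ell\to0$ is transversal. So by Lemma 2.1(ii), joining non-resonant surfaces gives a non-resonant surface. Also, joining a cusp to a non-resonant surface, with $o$ imposed at the other cusps of the latter, has in the limit the effect of imposing $o$.

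A *stub* is a connected surface $\Sigma$ with one cusp and no other ends. In an ideal network a regular stub imposes the line $\Theta_\ell L(\Sigma^\ell)$. If the rest of the network is uniformly transversal to such lines, then the whole network is tame by Lemma 2.1(i).

## 3. Detecting solutions in cusps

Cusp forms have zero trace, and so they cannot be influenced through the cusps. In this section we get rid of them. We begin with the basic building block.

**Lemma 3.1.** *There is a connected surface $J$ with three cusps such that for each $\lambda\in\Lambda$:*

(i) *no non-zero solution has zero trace at two cusps;*

(ii) *if $\lambda$ is low, then $J$ is non-resonant, and no non-zero solution has zero trace at one of the cusps $1,2$ and trace in $o$ at the other.*

*Proof.* Let $\mathcal E$ be the completed Eisenstein series of the modular group with eigenvalue $\lambda=s(1-s)$. It is real. Its constant term is
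$$e=\xi(2s)y^s+\xi(2-2s)y^{1-s},$$
where $\xi$ is the completed zeta function, and $e=y^{1/2}(\log y+c)$ if $s=1/2$ [Iw]. In all cases $e$ is not an eigenvector of $A$. So no non-zero element of the algebra $\mathbb RI+\mathbb RA$ annihilates $e$.

Let $Y:=\Gamma_0(p_1p_2)\backslash\mathbb H$ for distinct primes $p_1,p_2$. Its four cusps are indexed by the divisors $c$ of $p_1p_2$, and are permuted transitively by the Atkin–Lehner involutions. The solution $\sum_{d\mid p_1p_2}x_d\mathcal E(dz)$ has at $c$ the trace
$$\sum_dx_dD_{d*c}\,e,\qquad d*c:=dc/\gcd(d,c)^2.$$
Suppose that it vanishes at two cusps. Add and subtract the two equations. The operators $I\pm D_d$, $d>1$, are invertible. So $x=0$, provided that the matrices
$$D_{p_1},\qquad D_{p_2},\qquad(D_{p_1}\pm D_{p_2})(I\pm D_{p_1p_2})^{-1}$$
are not scalar. For each $\lambda$, the matrix $D_p$ is scalar for at most one prime $p$. The last two matrices tend to $D_{p_1}^{-1}$ as $p_2\to\infty$. Hence suitable primes exist. By isotropy, the traces above exhaust $L(Y)$.

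Let $\lambda$ be low. The trace at $c$ lies in $o$ if and only if $\sum x_d(d*c)^s=0$. These four equations are independent. The three with $c\ne1$ force $x$ to be proportional to $(1,-p_1^s)\otimes(1,-p_2^s)$. For this $x$ the trace at $p_1$ is $(D_{p_1}-p_1^s)(I-p_2^sD_{p_2})e\ne0$, and similarly at $p_2$.

Number the cusps $p_1,p_2,1,p_1p_2$ as $1,2,3,4$. Let $J_n$ have the conformal structure of $Y$, with cusp 4 replaced by a cone point of order $n$. The area forms satisfy $\rho_n<\rho$ by the Schwarz lemma, and $\rho_n\to\rho$ smoothly on compact sets.

Near the cone point the metric is $\ell^2\sinh^{-2}(\ell y)(dx^2+dy^2)$ with $\ell=2\pi/n$. So compactness holds as before, and normalized solutions grow at most polynomially in $y$, uniformly in $n$. The zero mode there is a spherical function. By the asymptotics of spherical functions, at a low energy its line tends to $o$.

Suppose that (i) or (ii) fails for infinitely many $J_n$, with normalized solutions $u_n$. By the above, a limit $u$ has zero trace at all four cusps. Thus $u\ne0$ decays exponentially. Green's formula and the conformal invariance of the Dirichlet integral give
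$$\int(\rho-\rho_n)\,u_nu=0.$$
The positive function $h_n:=\log(\rho/\rho_n)$ satisfies $-\Delta h_n=2(1-e^{-h_n})\le2h_n$ on $Y$. By Harnack's inequality, $h_n/h_n(z_0)$ is bounded above by a polynomial in $y$ and bounded away from zero on compact sets, uniformly in $n$. Divide the last identity by $h_n(z_0)$ and pass to a subsequential limit. We get $\int hu^2\rho=0$ with $h>0$, a contradiction. ∎

By (i), $J$ is regular, and the solutions with zero trace at a given cusp form a line. By isotropy, the non-zero traces of these solutions at cusp $i$ lie in a single line $b_i$. They span a plane in $b_1\oplus b_2\oplus b_3$ which contains no $b_i$. It follows that there are symplectic coordinates $(v_i,j_i)$ at the cusps such that
$$L(J)=\{v_1=v_2=v_3,\ j_1+j_2+j_3=0\},\qquad b_i=\{v_i=0\}.\tag{3-1}$$
These are Kirchhoff's laws for voltages $v_i$ and currents $j_i$. The same description holds for $J^\ell$ in nearby coordinates.

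If we impose a line other than $b_i$ at cusp $i$, then the other two traces become related by a linear isomorphism. By (ii), $b_1\ne o$ and $b_2\ne o$ at low energies.

**Lemma 3.2.** *For each $n_0$ there is a connected finite area surface $Q$, non-resonant at low energies, with a distinguished cusp and the following property. Let $u$ satisfy $\Delta u=\lambda u$, $\lambda\in\Lambda$. Suppose that its modes of order $|n|>n_0$ decay in the distinguished cusp, and that it decays in all other cusps. Then $u=0$.*

*Proof.* Join the cusps 2 of two copies of $J$ with a small $\ell=e^t\ell_n$, where $\Theta(t)b_2\ne b_2$ at high energies. On the resulting surface $Q_0$, call the two cusps 3 *inputs* and the two cusps 1 *outputs*. By (3-1) and Lemmata 2.1 and 2.3, $Q_0$ is non-resonant, and no non-zero solution has zero trace at both outputs.

Twist by the character $e^{2\pi i\theta\langle\cdot,\beta\rangle}$, where $\beta$ is an arc joining the inputs. The frequencies in the inputs now lie in $\pm\theta+\mathbb Z$. Compactness as $\theta\to0$ gives two statements for small $|\theta|$.

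(a) A twisted solution is zero if it has zero trace at the outputs and all its modes other than $\pm\theta$ decay in the inputs.

(b) At a low energy, a twisted solution is zero if it decays in the inputs and has traces in $o$ at the outputs.

For (b) we used that the line of the decaying mode $\sqrt yK_{s-1/2}(2\pi|\theta|y)$ tends to $o$.

For $0<\theta<1$, consider the twisted solutions which decay in the inputs and have zero trace, or respectively trace in $o$, at the outputs. They form the kernel of an elliptic boundary problem on the core, with finitely many additional linear conditions. This problem is analytic in $\theta$, and its kernel is trivial near $0$ and $1$. By the analytic Fredholm theorem the kernel is trivial outside a finite set.

Choose a large prime $p$ such that this set contains no fraction with denominator $p$. Let $Q$ be the $p$-fold cyclic cover of $Q_0$ defined by $\beta$. The distinguished cusp is the unique cusp over the first input. Decompose $u$ into components with characters $\theta=n/p$, $|n|<p/2$. Those with $|n|\le n_0$ vanish by (a). The others decay in the inputs and vanish by the choice of $p$. Non-resonance follows from the same decomposition. ∎

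**Proposition 3.3.** *Let $Y_\tau$ be a family of connected surfaces with ends, not necessarily regular, with a marked cusp. Join this cusp to the distinguished cusp of $Q$. If $n_0$ is large and then $\ell$ is small, no non-zero solution has zero trace at all the remaining cusps of $Q$.*

*Proof.* A solution on $Y_\tau$ with only a zero mode in the marked cusp lifts to a function on $\mathbb H$ which is invariant under a horocyclic subgroup and a non-elementary Fuchsian group. Such a function is constant, hence zero. By compactness there is $n_0$ such that every non-zero solution on every $Y_\tau$ has a non-zero mode with $0<|n|\le n_0$.

Suppose that the claim fails along a sequence $\ell\to0$. Let $M_Y$ and $M_Q$ be the norms of the offending solution $u$ on the two cores.

If $M_Q\ge cM_Ye^{-2\pi^2n_0/\ell}$ along a subsequence, apply (2-1) with $j=n_0$. It shows that $u/M_Q$ has a non-zero limit on $Q$ whose modes of order greater than $n_0$ decay. This contradicts Lemma 3.2.

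Hence $M_Q=o(M_Ye^{-2\pi^2n_0/\ell})$. Then $u/M_Y$ has a non-zero limit which is a solution on some $Y_\tau$. So some mode with $0<|n|\le n_0$ has Cauchy data of size at least $cM_Y$ at $y=a$. The logarithmic derivative of $(|u_n'|^2+4\pi^2n^2|u_n|^2)^{1/2}$ is at most $2\pi|n|$ in absolute value. Therefore $M_Q\ge c'M_Ye^{-2\pi^2n_0/\ell}$, a contradiction. ∎

## 4. Realization of scattering data

In this section we show that Lagrangians can be prescribed exactly, and independently at all energies of $\Lambda$.

Let $O\subset\mathbb R^d$ be bounded and open, and let $f$ be a continuous map from $\overline O$ to a compact Riemannian manifold $Z$. We call $z$ an *essential value of $f$ with margin $\epsilon$* if there is a continuous $h:\overline O\to\mathbb R^{d-\dim Z}$ such that:

- $f(\partial O\cap h^{-1}(0))$ misses the $\epsilon$-ball about $z$;
- $(f,h)$ has non-zero Brouwer degree at $(z,0)$.

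Margins are always taken small. Every point $\epsilon/3$-close to $z$ is then an essential value, with margin $\epsilon/3$, of every map $\epsilon/3$-close to $f$. Essential values persist when we form products or shrink $O$ to the preimage of a ball about $z$. They also persist under composition with a submersion: complete it to a local diffeomorphism and add the extra coordinates to $h$.

Let $\Lambda'\subset\Lambda$ contain all high energies. We call $\Lambda'$ *tunable* if the following holds. Each $z\in\prod_{\lambda\in\Lambda'}\mathbb P(V)$ whose low components equal $o$ is an essential value of $\tau\mapsto L(\Sigma_\tau)$, for some family of stubs which is regular on $\Lambda$ and non-resonant on $\Lambda\setminus\Lambda'$.

We will use tunability as follows. Let $l=(l_\lambda)_{\lambda\in\Lambda'}$ have *no* component equal to $o$, and let $\ell=e^t\ell_n$. Take the family corresponding to $z:=\lim\Theta_\ell l$. By Lemmata 2.1 and 2.3, for large $n$ the tuple $l$ is an essential value, with a fixed margin, of the imposed lines $\Theta_\ell L(\Sigma_\tau^\ell)$. On $\Lambda\setminus\Lambda'$ the imposed lines tend to $o$.

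**Lemma 4.1.** *The set of high energies is tunable.*

*Proof.* Join the cusps 1 and 2 of $J$, choosing $t$ with $\Theta(t)b_1\ne b_2$. We obtain a regular stub $\Sigma$ which is non-resonant at low energies. Join it to cusp 3 of another $J$ so that it does not impose $b_3$. This gives a non-resonant surface with two cusps. At each high energy its Lagrangian is the graph of a matrix $g$.

Put $h(t):=g\Theta(t)$, an element of the product of copies of $SL_2(\mathbb R)$ over the high energies. Attach to $\Sigma$ a chain of these two-cusped surfaces with neck lengths $e^{t_i}\ell_n$. We get stubs, non-resonant at low energies, whose lines tend to $h(t_1)\cdots h(t_r)L(\Sigma)$ as $n\to\infty$. It suffices to show that every point of $Z:=\prod\mathbb P(V)$ is a value of one of these maps at a point where that map is a submersion.

The matrix $h^{-1}\dot h$ is given by (2-2). Its component in the plane $[A,\mathfrak{sl}_2]$ is non-zero and rotates with frequency $2k$. These frequencies are distinct. Hence the span of the $h^{-1}\dot h(t)$ contains this plane in each factor separately. The plane is not preserved by all $\operatorname{Ad}h(t)$, for otherwise $h^{-1}\dot h\in\mathbb RA$. Thus the left-trivialized differentials of the words $h(t_1)\cdots h(t_r)$ together span the Lie algebra.

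Choose a word and a point where the rank is maximal. Denote the value by $w$ and the image of the differential by $\mathfrak w$. For any other word, the product $w'w$ has image $\mathfrak w+\operatorname{Ad}(w)^{-1}\mathfrak w'$. By maximality, $\mathfrak w$ is the whole Lie algebra.

Let $\mathcal S$ be the semigroup generated by the $h(t)^{-1}$. It has non-empty interior. The points of $Z$ not attained submersively form a proper closed $\mathcal S$-invariant set. So it remains to prove that a non-empty closed invariant set $F$ equals $Z$. We use induction on the number of factors (cf. [ST]).

Some $b\in\mathcal S$ has a hyperbolic first component. Otherwise the first projection of $\mathcal S$ would have an interior point of finite order, and would therefore be the whole group. The interior of $F$ is non-empty and invariant. By Lemma 2.1(iii) it contains a point whose first coordinate is the repelling point of $b$. Applying powers of $b$ and passing to a limit, we find a full fiber $\mathbb P(V)\times\{z'\}$ in $F$. The set of such $z'$ is closed and invariant. By induction it is everything. ∎

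**Lemma 4.2.** *$\Lambda$ is tunable.*

*Proof.* Let $\lambda\in\Lambda$ be low and suppose that $\Lambda':=\Lambda\cap(\lambda,\infty)$ is tunable. We show that $\Lambda'\cup\{\lambda\}$ is tunable.

By a *resonator* we mean a real analytic one-parameter family of connected finite area surfaces with a *main* cusp, having two properties:

- it is non-resonant on $\Lambda\cap(0,\lambda)$;
- at the energy $\lambda$ it is regular, imposing $o$ at the other cusps is transversal, and the resulting line at the main cusp crosses $o$.

This line is analytic in the parameter, since it comes from the kernel of an analytic elliptic boundary problem on the core. So crossings are isolated, and we may shrink the parameter interval around one of them at will.

*Step 1. A resonator exists.* Let $\Sigma_\xi$, $0\le\xi\le1$, be an analytic path of spheres with one cusp and cone points of orders $2,2,3$. Let $\Sigma_0$ be the 4-fold cover of the modular surface with monodromy generated by $(12)$ and $(234)$. In $\Sigma_1$, make a separating geodesic so short that there is an eigenvalue in $(0,\lambda)$.

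These surfaces have no cusp forms with eigenvalue $\mu\le1/4$, by Huxley's nodal argument [Hu]. Indeed, the nodal set of such a form, together with the cusp, is a graph on the sphere with even valences. So at least two nodal domains are discs. One of them contains at most one cone point, and hence has a finite cover which is a domain in $\mathbb H$. But Rayleigh quotients on $\mathbb H$ exceed $1/4$.

Thus for $0<\mu\le1/4$ we have a line $L_\mu(\Sigma_\xi)$. Let $\vartheta(\xi,\mu)$ be a continuous angle from $o$ to this line. A number $\mu<1/4$ is an eigenvalue exactly when $\vartheta\in\pi\mathbb Z$. As $\mu$ grows, these values are always crossed in the same direction, because the poles of the scattering function are simple with positive residues [Iw]. Normalize $\vartheta$ so that the crossings are upwards and $0<\vartheta<\pi$ for small $\mu$.

The formula for $e$ in Lemma 3.1 gives $\vartheta(0,\lambda)<\pi$. If $\Sigma_\xi$ has an eigenvalue in $(0,\lambda)$, then $\vartheta(\cdot,\lambda)\ge\pi$ near $\xi$. By analyticity,
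$$\xi_0:=\inf\{\xi\mid\vartheta(\xi,\lambda)>\pi\}$$
is a crossing point, and $\Sigma_{\xi_0}$ has no eigenvalue in $(0,\lambda)$. We obtain a resonator near $\xi_0$.

*Step 2. There is a resonator with one cusp which is regular on $\Lambda$ and non-resonant at all low energies other than $\lambda$.* By Corollary 2.4, for small $\ell$ the following operations turn resonators into resonators.

(a) Join the main cusp to cusp 1 of $J$, and declare cusp 3 to be main. With $o\ne b_2$ imposed at cusp 2, the surface $J$ induces a projective isomorphism from cusp 1 to cusp 3. The preimage of $o$ differs from $o$ by non-resonance. By Lemma 2.1(ii), the line imposed at cusp 1 crosses this preimage.

(b) Join a cusp other than the main one to a surface which is non-resonant on $\Lambda\cap(0,\lambda]$.

Apply (a) to the family from Step 1. Then apply (b), attaching $Q$ at cusp 2 as in Proposition 3.3. Fix a crossing point.

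For each $\mu\in\Lambda'$, impose a line $z_\mu$ at the main cusp, with $z_\mu=o$ if $\mu$ is low. By Proposition 3.3 this is transversal, and we get a Lagrangian at the other cusps. Every Lagrangian in $V^M$ is transversal to a generic sum of lines. Choose such lines, different from $o$, and impose them by stubs, using the tunability of $\Lambda'$. This is again operation (b). On a small parameter interval, no non-zero solution at the energy $\mu$ now has trace in $z_\mu$. This proves Step 2.

*Step 3.* Join this resonator to cusp 1 of $J$ with $\ell=e^t\ell_n$. Choose $t$ so that, at the crossing point and at high energies, the limiting imposed line is not $b_1$. At the low energies other than $\lambda$ this line is $o\ne b_1$. So for each $\mu\in\Lambda'$ we have a projective isomorphism from cusp 2 to cusp 3. For low $\mu$, the preimage of $o$ is not $o$.

Join to cusp 2 a family of stubs which imposes, essentially, the preimages of the required lines. Shrink the interval of the resonator and let $n\to\infty$. The map from the parameters to the lines at cusp 3 becomes arbitrarily close to a product of two maps. One has the essential value $o$ at the energy $\lambda$, as in (a). The other has the required essential value on $\Lambda'$. Both margins stay fixed. Regularity, and non-resonance below $\lambda$, follow from Corollary 2.4. ∎

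**Corollary 4.3.** *There are $\epsilon>0$ and finitely many regular families of stubs such that each point of $\prod_{\lambda\in\Lambda}\mathbb P(V)$ is an essential value of $\tau\mapsto L(\Sigma_\tau)$, with margin $\epsilon$, for one of them.*

*Proof.* Impose lines of slopes $a_i=j_i/v_i$ at the cusps 1 and 2 of $J$, with $a_2\ne\infty$. By (3-1) the line at cusp 3 has slope $-a_1-a_2$, and it depends on the two lines submersively. The line $o$ has finite slope at cusps 1 and 2. So every line at cusp 3 is obtained without imposing $o$. Apply Lemma 4.2 and the compactness of $\prod\mathbb P(V)$. ∎

**Proposition 4.4.** *Let $Y$ be a connected surface with periodic ends and one cusp. For each $\lambda\in\Lambda$ let a Lagrangian $L_\lambda\subset\mathcal P\oplus\mathcal P$ be given. Then $(L_\lambda)$ is an essential value of $\tau\mapsto L(Y_\tau)$ for a regular family of connected surfaces, obtained by opening the cusp of $Y$ and attaching a compact surface.*

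*Proof.* *Step 1. Reduction to a condition at cusps.* Attach $Q$ as in Proposition 3.3. We get a regular surface $Y_1$ with $M\ge2$ cusps such that $L(Y_1)\cap(\mathcal P\oplus\mathcal P)=0$.

Put $I:=L(Y_1)\cap V^M$. There is a symplectic splitting $V^M=\mathcal Z\oplus(I\oplus I')$, with $I'$ isotropic, in which $L(Y_1)$ is the sum of $I$ and the graph of an anti-symplectic isomorphism $\mathcal Z\to\mathcal P\oplus\mathcal P$. Let $B$ be the sum of $I'$ and the preimage of $L_\lambda$. Then $B$ is transversal to $L(Y_1)$, the reduction is $L_\lambda$, and the reduction depends submersively on $B$.

*Step 2. An electrical network.* A *link* between two cusps is a relation between their traces given by a matrix of determinant $-1$. Examples are
$$\text{a wire }(v,j)\mapsto(v,-j),\quad\text{a shunt }(v,j)\mapsto(v,bv-j),\quad\text{a resistor }(v,j)\mapsto(v+rj,-j),\ r\ne0.$$
In suitable symplectic coordinates at the $M$ cusps, $B=\{j=\mathsf Bv\}$ with $\mathsf B$ symmetric.

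A tree of copies of $J$ linked by wires is a Kirchhoff node of any desired valence. Take $M$ nodes of valence $2M-1$. Link the $i$-th node to the $i$-th cusp of $Y_1$ by a shunt, and link each pair of nodes by two resistors. All traces in this network are determined by $v$. The off-diagonal entries of its response matrix are sums of two arbitrary non-zero numbers, and the shunts adjust the diagonal freely.

So one and the same network admits, for each $\lambda$, link matrices for which it is transversal, produces $L_\lambda$, and depends submersively on these matrices. By Lemma 2.3 this remains true, uniformly and with nearby matrices, after all cusps are opened.

*Step 3. Realization of links.* Replace each link by a chain of four copies of $J$. Cusp 2 of each copy is joined to cusp 1 of the next, and each cusp 3 is joined to a stub. The two ends of the chain are joined to the linked cusps. All new necks have length $\ell=e^t\ell_n$, where $\Theta(t)b_2\ne b_1$ at high energies.

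Consider the ideal network, with currents oriented along the chain. A copy of $J$ whose stub imposes a finite slope transmits $(v,j)$ by $\mathsf n(x):=\begin{pmatrix}1&0\\x&1\end{pmatrix}$, where $x$ is this slope up to sign. An inner neck transmits by a tame matrix $h$. The angle between $\Theta_\ell b_2$ and $b_1$ is bounded below, so $1/h_{12}$ is tame too. Write
$$h=\mathsf n(x')\begin{pmatrix}0&h_{12}\\-1/h_{12}&0\end{pmatrix}\mathsf n(x'').$$
Then, up to tame constant factors and tamely invertible affine changes of the slopes, the matrix of the link is
$$\mathsf n(x_1)\mathsf n(x_2)^{\mathsf T}\mathsf n(x_3)\mathsf n(x_4)^{\mathsf T}=\begin{pmatrix}1+x_2x_3&x_2\\x_1+x_3+x_1x_2x_3&1+x_1x_2\end{pmatrix}\mathsf n(x_4)^{\mathsf T}.$$
Given a tame $g\in SL_2(\mathbb R)$, choose $x_4\in\{0,1\}$ so that $1/(g_{12}-x_4g_{11})$ is tame, and solve for $x_1,x_2,x_3$. Thus $g$ is attained at tame slopes, and the differential there has a tame right inverse.

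*Step 4. Passage to the true surface.* The ideal Lagrangian is a rational function $\Psi_\ell(z)$ of the tuple $z$ of lines $L(\Sigma^\ell)$ of the stubs. We have found $z_\ell$ with $\Psi_\ell(z_\ell)=(L_\lambda)$.

The network is tame at $z_\ell$. Indeed, errors in the matching conditions inside a link produce a tamely larger error in the link relation. By Step 2 these errors bound the traces outside the links, once the traces at the periodic ends are given. The traces inside the links are then tamely bounded.

Hence on a ball of radius $\ell^C$ about $z_\ell$ the network is tame, $d\Psi_\ell$ has a tame right inverse, and the second derivatives of $\Psi_\ell$ are tame. Choose the families of stubs by Corollary 4.3 and restrict their parameters to the preimage of this ball. Then $(L_\lambda)$ is an essential value of the ideal map with margin at least $\ell^{C'}$. By Corollary 2.4 the true surfaces are regular, and the true map differs from the ideal one by $O(\ell^\infty)$. It remains to fix a small $\ell$. ∎

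## 5. Surgery with prescribed eigenvalues

A *weighted surface* is a closed surface with a probability measure which is a positive multiple of the area on each component. It defines a $G$-action on a finite union of spaces $G/\Gamma$.

Let $E=E_0\oplus E_1\oplus\dots\oplus E_n$ be a Euclidean space, and let $t=(t_1,\dots,t_n)$ have distinct positive coordinates. A *model at $t$* is a linear isometry $W$ from $E$ to the real $L^2$-space of such an action such that:

- $WE_0$ consists of harmonic 1-forms;
- $WE_i\subset\ker(\Delta-t_i)$ for $i\ge1$.

The model is *exact* if the surface is connected and $WE_i=\ker(\Delta-t_i)$ for $i\ge1$.

**Theorem 5.1.** *Let $W$ be a model at $t$, let $\mathcal U$ be a neighborhood of its law, and let $\ell_*>0$. Then there is $\delta>0$ such that at each $t'$ with $|t'-t|\le\delta$ there is an exact model with law in $\mathcal U$. These laws can be taken from a compact subset of $\mathcal U$ consisting of laws of models on connected surfaces with a closed geodesic of length $\ell_*$.*

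*Proof.* Passing to finite covers does not change the law. So we may assume that the surface $S$ has no cone points. Repeating components and orthonormalizing, we may also assume that its measure is the normalized area. This changes the law arbitrarily little.

Put $\Lambda:=\{t_1,\dots,t_n\}$ and form $\widetilde S$ by Lemma 2.2. Cut $\widetilde S$ into its two halves. Attach all the pieces to one connected surface with geodesic boundary, one cusp, and a pants curve of length $\ell_*$. By Proposition 4.4 we get a regular family $Y_\tau$ for which the diagonal of $\mathcal P\oplus\mathcal P$, at all energies, is an essential value with some margin $\epsilon$. This family stays fixed from now on.

Join the periodic ends. We obtain connected closed surfaces
$$S_{N,\tau}=(P_1\cup\dots\cup P_N)\cup\Omega_\tau,$$
where the compact piece $\Omega_\tau$ does not depend on $N$. Let $L_{N,\tau}$ be the tuple of Lagrangians of broken solutions. For large $N$ it is uniformly $\epsilon/4$-close to $L(Y_\tau)$. A broken solution is a true eigenfunction exactly when its trace lies in the graph $B_N$ of the $N$-th power of the deck transformation on $\mathcal P$.

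At the energy $t_i$, both $B_N$ and the diagonal contain $I_i:=\{(\phi,\phi)\mid\phi\in WE_i\}$. In the symplectic quotient by $I_i$, the Lagrangians transversal to the image of $B_N$ are dense. So there is a tuple $L^*$, which is $\epsilon/3$-close to the diagonal, with
$$L_i^*\cap B_N=I_i\quad\text{for all }i.$$
By essentiality, $L_{N,\tau}=L^*$ for some $\tau$. For any such $\tau$, the eigenspace of $t_i$ on $S_{N,\tau}$ consists precisely of the solutions $u_\phi$ with trace $(\phi,\phi)$, $\phi\in WE_i$. By Lemma 2.3 and (2-3),
$$\|u_\phi\|_{L^2(\Omega_\tau)}+\|u_\phi-\phi\|_{L^2(P_1\cup\dots\cup P_N)}\le C\|\phi\|.\tag{5-1}$$
The norms on the left use unnormalized area, and $C$ does not depend on $N$ or $\tau$.

Now let $\alpha\in WE_0$. The total periods of $\alpha$ and $*\alpha$ over $\partial\Omega_\tau$ vanish. As $\Omega_\tau$ is connected, both forms extend over it as closed forms of bounded norm. The extension of $\alpha$ is then closed and lies at a bounded distance from a co-closed form. By the Hodge decomposition its harmonic part $u_\alpha$ also satisfies (5-1).

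Orthonormalize the $u_\phi$ and $u_\alpha$ with respect to normalized area. We obtain an exact model at $t$. Its law tends to that of $W$ as $N\to\infty$, uniformly in the admissible $\tau$. Indeed, couple $S_{N,\tau}$ with the $N$-fold cyclic cover of $S$ along their common part. By (5-1) the functions differ by $O(N^{-1/2})$ in normalized $L^2$. The points within a fixed distance of the cut have measure $O(1/N)$. Fix $N$ so that all these laws lie in the interior of $\mathcal U$.

For $t'$ near $t$, define broken solutions at the energies $t_i'$ with the same spaces of jumps as before. Define their traces by the flux against the same spaces $\mathcal P$ across the middle curve. Since $N$ is fixed, the proof of Lemma 2.3 shows that these traces form Lagrangians $L_{N,\tau}(t')$, continuous in $(\tau,t')$, and that they determine the solutions. True eigenfunctions still correspond to $B_N$.

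For small $\delta$, the equation $L_{N,\tau}(t')=L^*$ has a solution $\tau$ whenever $|t'-t|\le\delta$. The solutions $(\tau,t')$ form a compact set. They give exact models which depend continuously on $(\tau,t')$. If $\delta$ is small, their laws lie in $\mathcal U$. ∎

## 6. Realization of unitary representations

In this section we prove the Main Theorem. Fix $\sigma$, $m$ and $R$, and take $\ell_*$ from Lemma 1.2. Let $H$ be the real Hilbert space of those $f\in L^2(\sigma;\ell^2)$ with $f_i(\lambda)=0$ for $i>m(\lambda)$.

A *block* is a non-empty compact nowhere dense set $C\subset(0,\infty)$ such that $C$ is the support of $\sigma|_C$ and $m$ is constant on $C$. A *scheme* consists of finitely many disjoint blocks, finite ranks $1\le r_C\le m|_C$, and an integer $k\ge0$. It determines the space
$$E:=\mathbb R^k\oplus\bigoplus_CE_C\subset\ell^2\oplus H,\qquad E_C:=1_C\otimes\mathbb R^{r_C},$$
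and the compact set $\Pi:=\prod_CC$. The summand $\mathbb R^k$ plays the role of $E_0$.

A *condition* $(E,\mathcal U)$ is a scheme together with an open convex set $\mathcal U\subset\mathcal M(E)$ such that *at every $t\in\Pi$* there is a model with law in $\mathcal U$. A condition $(E',\mathcal U')$ *extends* it if $E\subset E'$, each old block is a union of new blocks, and restriction to $E$ maps $\mathcal U'$ into $\mathcal U$.

We first describe how to refine a scheme. Partition each block $C$ into finitely many relatively open compact pieces, which can be made arbitrarily small. Give them the rank $r_C$. Then $\Pi$ splits into boxes $B=\prod_CC_B$, with weights
$$p_B:=\prod_C\sigma(C_B)/\sigma(C).$$
A point $t'$ for the refined scheme selects one number in each piece. Hence it selects a point $t^B$ in each box.

Given models $W_B$ at the points $t^B$, form the union of their surfaces with weights $p_B$. For a piece $C'\subset C$ and $x\in\mathbb R^{r_C}$, put
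$$W'(1_{C'}\otimes x):=\sum_{B:\,C_B=C'}W_B(1_C\otimes x),\tag{6-1}$$
each summand being extended by zero. Since $\sum_{B:C_B=C'}p_B=\sigma(C')/\sigma(C)$, this is isometric. On $\mathbb R^k$, put $W':=\sum_BW_B$. Then $W'$ is a model at $t'$. Its restriction to $E$ has the law $\sum_Bp_B\operatorname{law}(W_B)$.

**Lemma 6.1.** *If we refine a scheme, add a block, or increase $k$ or a rank, then the preimage of $\mathcal U$ under restriction defines an extension of $(E,\mathcal U)$.*

*Proof.* For a refinement use (6-1) and convexity. In the other cases, add to a model a component of small weight which carries the new eigenfunction or harmonic form, and renormalize.

Such a component exists, because every $\lambda>0$ is an eigenvalue of a closed surface of genus 2. This follows from the connectedness of Teichmüller space. Indeed, $\lambda_1$ takes arbitrarily small values and exceeds $1/4$ on the Bolza surface, while $\inf\lambda_j\le1/4$ for every $j$ [Bu, Chapter 8]. ∎

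**Lemma 6.2.** *Let $(E,\mathcal U)$ be a condition. Suppose that for each $t\in\Pi$ we are given:*

- *a model at $t$ with law in $\mathcal U$;*
- *finitely many normalized eigenfunctions $\psi_i$ on its surface, whose eigenvalues are positive, distinct, and not coordinates of $t$;*
- *a neighborhood $\mathcal N_t$ of the joint law of the model and the $\psi_i$.*

*Then there are a refinement, points $t(B)\in\Pi$, and additional blocks $C_{B,i}$ of rank one with the following property. At each point for the enlarged scheme there is a model which is the union, with weights $p_B$, of models with laws in $\mathcal N_{t(B)}$. It sends the unit vector of $C_{B,i}$ to $p_B^{-1/2}$ times the $i$-th additional eigenfunction on the component $B$. Its restriction to $E$ has law in $\mathcal U$.*

*Proof.* Shrink $\mathcal N_t$ so that it restricts into $\mathcal U$. Theorem 5.1, applied to the model enlarged by the $\psi_i$, gives a radius $\delta_t$. Since $\Pi$ is compact, we can refine so that each box $B$ lies within $\delta_{t(B)}$ of some point $t(B)$, in the maximum norm.

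Choose $C_{B,i}$ within $\delta_{t(B)}$ of the eigenvalue of $\psi_i$. These blocks can be taken disjoint from each other and from the old ones. Here we use that blocks are nowhere dense and that $\sigma$ charges every interval. Now use Theorem 5.1 in each box and form the union (6-1). ∎

**Lemma 6.3.** *Let $(E,\mathcal U)$ be a condition and let $\epsilon>0$. Let $\Phi$ be a real bounded continuous $K$-invariant function on $\mathcal F^E$. Let $\mathcal V\subset\mathcal M(E)$ be an open convex set containing all laws disjoint from $R$. Then there is an extension $(E',\mathcal U')$ such that:*

(i) *the restriction of $\mathcal U'$ to $E$ lies in a closed ball of radius at most $\epsilon$ contained in $\mathcal U\cap\mathcal V$;*

(ii) *for some $c\in\mathbb R$ and $v\in E'\cap H$, we have $\|\Phi-c-W_\nu v\|_{L^2(\nu)}<2\epsilon$ for all $\nu\in\mathcal U'$.*

*Proof.* By Theorem 5.1 and the compactness of $\Pi$, there is a compact set $\mathcal K\subset\mathcal U\cap\mathcal V$ which contains the law of a model at each $t\in\Pi$. The barycenters of measures on $\mathcal K$ form a compact subset of $\mathcal U\cap\mathcal V$. Decrease $\epsilon$ so that its $2\epsilon$-neighborhood also lies in $\mathcal U\cap\mathcal V$.

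Put
$$a(\nu):=\Big(\int\Phi\,d\nu,\ W_\nu^*\Phi\Big)\in\mathbb R\oplus E.$$
This vector is continuous and affine in $\nu$ by (1-2). Apply Theorem 5.1 and compactness again. We get a refinement and laws $\nu_B\in\mathcal K$ with the following property. At every point of $B$ there is a model whose law is $\epsilon$-close to $\nu_B$ and whose vector $a$ is $\epsilon$-close to $a(\nu_B)$.

Form the models (6-1). Their restrictions to $E$ have laws $\epsilon$-close to the fixed barycenter $\sum p_B\nu_B$. Formula (6-1) also embeds the sum of $\mathbb R$ and the refined space isometrically in $\bigoplus_B(\mathbb R\oplus E)$, with weights $p_B$. The vector $a$ of the refined model is the orthogonal projection of the tuple of vectors $a$ of the $W_B$. Hence it is $\epsilon$-close to a fixed vector $(c,v_0)$, and $v_0\in H$ since $\Phi$ is $K$-invariant. These two inequalities define an extension which satisfies (i).

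At each point $t$ for this extension take an *exact* model $W$, by Theorem 5.1. Then $\Phi$ is a function on a connected closed surface. Its projection to the constants and the eigenspaces of the coordinates of $t$ is $\epsilon$-close to $c+Wv_0$. Therefore
$$\Big\|\Phi-c-Wv_0-\sum_ib_{t,i}\psi_i\Big\|<2\epsilon$$
for finitely many eigenfunctions $\psi_i$ as in Lemma 6.2. Let $\mathcal N_t$ be defined by this inequality, and apply that lemma. Put
$$v:=v_0+\sum_{B,i}p_B^{1/2}\,b_{t(B),i}\,e_{B,i},$$
where $e_{B,i}$ is the unit vector of $C_{B,i}$. All the resulting models satisfy the inequality in (ii). It defines an open convex set of laws, so we may add it to the condition. ∎

**Lemma 6.4.** *Let $Z\subset G\setminus\{1\}$ be compact and let $\epsilon>0$. Each condition has an extension $(E',\mathcal U')$ such that*
$$\nu\{F\mid gF=F\text{ for some }g\in Z\}<\epsilon\quad\text{for all }\nu\in\mathcal U'.$$

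*Proof.* The set in braces is closed, so the inequality is open and convex. At each $t$ take a model on some $G/\Gamma$. By residual finiteness we may pass to a torsion free subgroup of finite index with so large a systole that no conjugate of $\Gamma$ meets $Z$.

The stabilizer in $G$ of a non-constant eigenfunction, lifted to $\mathbb H$, is a lattice containing $\Gamma$. By Weyl's law, for each lattice $\Gamma'\supsetneq\Gamma$ there are eigenfunctions with arbitrarily large eigenvalues which are not $\Gamma'$-invariant. So finitely many eigenfunctions, with distinct large eigenvalues, have common stabilizer $\Gamma$. Once they are added, the set in braces has measure zero. Apply Lemma 6.2. ∎

*Proof of the Main Theorem.* Realize $R$ as a continuous action on a compact metric space. Let $\Psi$ be bounded and continuous on $\mathcal F^E$, and let $h$ be a continuous mean zero function on the space of $R$. Denote by $\mathcal V(\Psi,h,\epsilon)$ the set of laws $\nu$ such that
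$$\sup\Big|\int\Psi\otimes h\,d\eta\Big|<\epsilon,$$
the supremum being taken over all joinings $\eta$ of $\nu$ with $R$. This set is open, because limits of joinings are joinings. It is convex, because $R$ is ergodic, so that a joining with a barycenter is an integral of joinings. It contains all laws disjoint from $R$.

For each scheme fix a countable $\mathbb Q$-algebra of bounded continuous functions on $\mathcal F^E$ which contains $1$ and separates points. It is dense in every real $L^2(\nu)$. Starting from the empty scheme, construct successive extensions $(E_n,\mathcal U_n)$. By a diagonal enumeration we arrange the following.

(a) By Lemma 6.1, the blocks exhaust $\sigma$, their diameters tend to zero, the ranks increase to $m$, and $k\to\infty$. Thus $\bigcup E_n$ is dense in $\ell^2\oplus H$.

(b) Lemma 6.3 is applied, with arbitrarily small $\epsilon$, to the $K$-average of each $\Psi$ from each of the algebras. It is also applied to each $\mathcal V(\Psi,h,\epsilon)$, with $h$ in a countable dense set.

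(c) Lemma 6.4 is applied with $\epsilon\to0$ and with the sets $Z$ increasing to $G\setminus\{1\}$.

By Lemma 6.3(i) and completeness, the restrictions of the $\mathcal U_j$ to $E_n$ shrink, as $j\to\infty$, to a single law $\nu_n\in\mathcal U_n$. These laws are consistent. Let $T$ be the action on their inverse limit $(X,\mu)$. It is free by (c) and disjoint from $R$ by (b). By (1-2), the maps $W_{\nu_n}$ extend to an isometry $W:\ell^2\oplus H\to L^2(X,\mu)$.

Let $v,v'\in E_n\cap H$, and let $W_j$ be a model for the $j$-th condition, $j\ge n$, at some point $t$. Then
$$\langle U(g)W_jv,W_jv'\rangle=\sum_C\varphi_{t_C}(g)\langle1_Cv,v'\rangle.$$
Let $j\to\infty$. By (a) and (1-2),
$$\langle U_T(g)Wv,Wv'\rangle=\int\varphi_\lambda(g)\langle v(\lambda),v'(\lambda)\rangle\,d\sigma(\lambda).$$
By (1-1), $WH$ generates a copy of $\int^\oplus\bigoplus_1^{m(\lambda)}\pi_\lambda\,d\sigma(\lambda)$. By Lemma 6.3(ii), every real $K$-fixed vector of $L^2(X,\mu)$ lies in $\mathbb R1\oplus WH$. So the spherical parts of $U_T$ and $U_{\sigma,m}$ agree. In particular, $T$ is ergodic and hence mixing.

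Each unit vector of $W\ell^2$ has the matrix coefficient of a harmonic form. Since this space is infinite dimensional, $\mathcal D_2^+$ and its conjugate $\mathcal D_2^-$ have infinite multiplicity. The remaining discrete series are covered by Lemma 1.1. ∎

**Corollary 6.5.** *If $\sigma$ has full support, then $U_{\sigma,m}$ is the Koopman representation of uncountably many pairwise disjoint free mixing actions.*

*Proof.* Given countably many such actions, let $R$ be their product. It is ergodic, and the Main Theorem gives one more. ∎

**Corollary 6.6.** *A separable direct integral of principal series representations $\pi_\lambda$, $\lambda\ge1/4$, is the principal series part of the Koopman representation of a free ergodic action if and only if its support is $[1/4,\infty)$.*

*Proof.* Necessity is Lemma 1.1. For sufficiency, add Lebesgue measure on $(0,1/4)$ and apply the Main Theorem. ∎

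Let $\Gamma$ be a torsion free cocompact lattice. The *universal odometer* of $\Gamma$ is the odometer associated with a nested sequence which is cofinal among the subgroups of finite index.

**Corollary 6.7.** *There is a free mixing action which has the same Koopman representation as the universal odometer but is disjoint from it.*

*Proof.* The representations of a surface group with finite image are dense in its unitary dual [LS]. Each $\pi_\lambda$ is contained in $\operatorname{Ind}_\Gamma^G(\pi_\lambda|_\Gamma)$. By continuity of induction, the Koopman representation of the odometer has full support. Its discrete series multiplicities are infinite by the Riemann–Roch theorem. Hence it has the form $U_{\sigma,m}$, and we take the odometer as $R$. ∎

## 7. Concluding remarks and open problems

The long cyclic covers in Theorem 5.1 create many eigenvalues in $(0,1/4)$. Full support of $\sigma$ is used only in Lemma 6.2, where the new eigenvalues have to be absorbed. Lemma 1.1 shows that, for free actions, the hypothesis is necessary on $[1/4,\infty)$.

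**Problem 7.1.** Does the Main Theorem hold whenever the support of $\sigma$ contains $[1/4,\infty)$?

The representations $\mathcal D_2^\pm$ are not integrable, and Lemma 1.1 does not apply to them.

**Problem 7.2.** For which $(\sigma,m)$ can $\mathcal D_2^\pm$ be given a prescribed finite multiplicity?

Our construction uses deformations of lattices throughout. These are not available in higher rank, so von Neumann's structure theorem may survive there.

**Problem 7.3.** Let $T$ be an ergodic action of a simple Lie group $G$ of higher rank such that $U_T$ is a direct sum of irreducible representations. Is $T$ a factor of the action on $(G\times G')/\Gamma$ for some locally compact group $G'$ and some lattice $\Gamma$?
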